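\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\cP{{\cal P}}
\def\cS{{\cal S}}
\def\cB{{\cal B}}
\def\cN{{\cal N}}
\def\SH{{\rm SH}}
\def\rank{{\rm rank}\,}
\def\hb{\hfill\vrule height0.18cm width0.14cm}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }

\title{Finiteness and growth of closed characteristics\\
on star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that a non-degenerate compact star-shaped hypersurface in
$\R^{2n}$ carries either finitely many prime closed characteristics, or so many
that the reciprocals of their periods have a divergent sum. No convexity or
index condition is imposed. The first alternative occurs exactly when the
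filtered symplectic homology mod $2$ has bounded dimension. As a consequence we
prove the conjecture of \c{C}ineli, Ginzburg and G\"urel that a non-degenerate
hypersurface with one-dimensional filtered symplectic homology has finitely many
prime closed characteristics.}
\end{abstract}

{\bf Key words}: Closed characteristic, growth rate, common index jump,
symplectic homology, Smith inequality.

{\bf 2020 Mathematics Subject Classification}: 37J46, 53D40, 58E05.

\section{Introduction and main results}

Let $W\subset\R^{2n}$, $n\ge2$, be a compact domain whose smooth boundary
$\Sigma$ is strictly star-shaped with respect to the origin. The standard
Liouville form restricts to a contact form $\alpha$ on $\Sigma$. A {\it closed
characteristic}, or briefly an {\it orbit}, is a periodic trajectory $y$ of the
Reeb flow of $\alpha$, taken up to time translation. We write $\tau(y)$ for its
period, $i(y)$ for its Conley--Zehnder index, $\hat i(y)$ for its mean index and
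$y^m$ for its $m$-fold cover. An orbit is {\it prime} if it covers no other
orbit, and $\cP$ denotes the set of prime orbits. The hypersurface is
{\it non-degenerate} if the linearized return map of no orbit, prime or not, has
the eigenvalue $1$. It is then called {\it dynamically convex} if $i(y)\ge n+1$
for all $y$. Put
$$ \cN(T)=\#\{x\in\cP\mid \tau(x)\le T\},\qquad
   \sigma=\sum_{x\in\cP}\frac1{\tau(x)}=\int_0^\infty\frac{\cN(T)}{T^2}\,dT. $$

Rabinowitz \cite{Rab} proved that $\cP\ne\emptyset$. For $n=2$ the set $\cP$ has
two or infinitely many elements (cf. \cite{HWZ}, \cite{CHHL}). For $n\ge3$, most
lower bounds for $\#\cP$ rest on the common index jump theorem of Long and Zhu
\cite{LZ} and its refinements in \cite{DLW} and \cite{GG20}. In 2024,
\c{C}ineli, Ginzburg and G\"urel \cite{CGG} obtained $\#\cP\ge n$ for all
dynamically convex hypersurfaces. Later work on the size of a finite set $\cP$
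includes \cite{CGG26b} and \cite{FZ}.

If $\cP$ is infinite, the basic problem is to bound $\cN(T)$ from below. In low
dimensions this is done by Hingston's theorem on Riemannian $2$-spheres
\cite{Hin}, or by surface dynamics (cf. \cite{FH}). See \cite{FP} for recent
work on growth rates. For a star-shaped hypersurface with $n\ge3$, the homology
that the orbits have to generate has rank at most one in each degree, and the
iterates of $n$ orbits are enough for it. So the Morse inequalities give no
growth. To our knowledge it was not known, even for non-degenerate convex
$\Sigma$, whether $\cN(T)$ could tend to infinity arbitrarily slowly.

A second problem concerns the filtered symplectic homology $\SH^t(W;\F)$ over a
field $\F$. By Theorem C of \cite{CGG}, if $\Sigma$ is dynamically convex and
$\cP$ is finite, then
\begin{equation}
\dim\SH^t(W;\F)=1\qquad\mbox{for all } t>0. \label{one}
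\end{equation}
In Section 1.2 of \cite{CGG} the converse is conjectured, at least for
non-degenerate $\Sigma$. It is observed there that (\ref{one}) gives dynamical
convexity, and that the difficulty is the finiteness of $\cP$.

Our main result gives an answer to the first problem.

\st{Theorem 1.1.} {\it Let $\Sigma\subset\R^{2n}$, $n\ge2$, be a non-degenerate
compact star-shaped hypersurface. Then either $\cP$ is finite, or
$$ \sum_{x\in\cP}\frac1{\tau(x)}=\infty . $$
In the second case, for every $\epsilon>0$,}
$$ \limsup_{T\to\infty}\ \cN(T)\,\frac{\log T\,(\log\log T)^{1+\epsilon}}{T}
   =\infty . $$

Theorem 1.1 is contained in the following characterization. It also covers
subcritical Weinstein domains with $c_1=0$ and domains of restricted contact
type in $\R^{2n}$.

\st{Theorem 1.2.} {\it Let $W$ be a Liouville domain of dimension $2n\ge4$ with
$c_1(TW)=0$, $\SH(W;\F_2)=0$ and non-degenerate boundary. The following are
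equivalent:

(i) $\cP$ is finite;

(ii) $\sigma<\infty$;

(iii) $\sup_t\dim\SH^t(W;\F_2)<\infty$.

\noindent When they hold, every orbit has positive mean index.}

\medskip

This settles the second problem for non-degenerate hypersurfaces.

\st{Corollary 1.3.} {\it Let $\Sigma\subset\R^{2n}$ be as in Theorem 1.1.

(i) For any one field $\F$, (\ref{one}) holds if and only if $\Sigma$ is
dynamically convex and $\cP$ is finite.

(ii) If the number of good orbits of index $j$ is bounded independently of $j$,
then $\cP$ is finite. In particular this holds for the perfect Reeb flows of
\cite{Gur} on $\Sigma$.}

\medskip

One step of the proof parallels the work of Duan and Xie \cite{DX} on closed
geodesics of Finsler $4$-spheres. They use the enhanced common index jump
theorem to reproduce the first iterates of all prime orbits simultaneously near
one large degree, and then count their contributions degree by degree. There the
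set of prime orbits is finite by hypothesis. Here finiteness is the conclusion,
so we let the jump act on an arbitrary finite set of iterates, and look for a
bound on the count which does not depend on that set.

The proof runs as follows. First, the Smith inequality gives arbitrarily long intervals on which
$\dim\SH^t$ equals its maximum $M$. We sharpen this inequality so that it sees
one orbit at a time (Lemma 2.4). It follows that in such an interval at most $M$
odd iterates have any given index (Lemma 3.2). Second, a common index jump
carries any finite configuration into one of these intervals, where the bound
applies. Finally, a family of arithmetic progressions with boundedly many points
in every unit interval has only finitely many incommensurable steps (Lemma 2.7),
and this yields finiteness in Section 3.2. In Section 4 we show what remains
true without non-degeneracy.

\st{Remark 1.4.} (i) The closest earlier work is \cite{CGG}. The combination of
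the Smith inequality, a uniform vanishing theorem and index recurrence is
introduced there for finite $\cP$, following the use of the first two by
Shelukhin \cite{She} for Hamiltonian diffeomorphisms. The implication
(i)$\Rightarrow$(iii) is essentially in \cite{CGG}. The new part of Theorem 1.2
is that (ii) and (iii) each imply (i).

(ii) W. Wang conjectured that no orbit has mean index zero when $\cP$ is finite
(cf. \cite{LLX}, which studies symmetric hypersurfaces in $\R^4$). Theorem 1.2
confirms this for non-degenerate $\Sigma$, and Theorem 4.3 for the homologically
essential orbits of any $\Sigma$. For non-degenerate $\Sigma$ with finite $\cP$,
negative mean indices were already excluded in Theorem B of \cite{CGG26a}.

(iii) The growth estimate of Theorem 1.1 is obtained along a sequence of values
of $T$ only. We do not determine $\#\cP$ in the finite case.

\medskip

Throughout, $\N=\{1,2,\ldots\}$, $\N_0=\N\cup\{0\}$, $\F_p=\Z/p\Z$, $[a]$ is the
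integer part of $a$, and $|J|$ is the measure of $J\subset\R$. An {\it odd
iterate} is an orbit $x^m$ with $x\in\cP$ and $m$ odd. Two positive numbers are
{\it commensurable} if their ratio is rational.

\section{Morse theory and indices of closed characteristics}

In Sections 2 and 3, $W$ is a Liouville domain of dimension $2n\ge 4$ with
$c_1(TW)=0$ and non-degenerate boundary $(\Sigma,\alpha)$. All free homotopy
classes of orbits are included, and indices refer to a fixed trivialization of
$\det_{\bf C}TW$. There are finitely many orbits below any given period, so the
set $\cS$ of all periods is closed and discrete.

\subsection{Filtered symplectic homology}

For $t\in(0,\infty)\setminus\cS$, the graded vector space $\SH^t=\SH^t(W;\F)$ is
finite-dimensional and locally constant in $t$. For small $t$ it is
$H_{*+n}(W,\Sigma;\F)$. We write $\SH^{t\pm}$ for its one-sided limits at any
$t>0$. An orbit $x^m$, $x\in\cP$, is {\it good} if $i(x^m)-i(x)$ is even. Odd
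iterates are good.

\st{Lemma 2.1.} (cf. \cite{CFHW}, \cite{Vit}, and for (ii) \cite{BO},
\cite{Zha}) {\it (i) For $t\in\cS$ there is an exact sequence
\begin{equation}
\cdots\to\SH^{t-}_j\to\SH^{t+}_j\to\bigoplus_{\tau(y)=t}C_j(y)
\stackrel{\partial}{\longrightarrow}\SH^{t-}_{j-1}\to\cdots. \label{les}
\end{equation}
If $y$ is good or $\F$ has characteristic $2$, the local homology $C(y)$ has a
basis $\check y,\hat y$ in degrees $i(y)$ and $i(y)+1$. Otherwise $C(y)=0$.

(ii) Rotation of loops induces an operator $\Delta$ of degree one on the terms
of (\ref{les}), commuting with its maps up to sign. If $y=x^m$ is good, with
$x\in\cP$, then $\Delta\check y=\pm m\hat y$.}

\medskip

We denote by $\partial_y$ the restriction of $\partial$ to $C(y)$. Unless
another field is named, $\F=\F_2$, and we put $b(t)=\dim\SH^t(W;\F_2)$.

\st{Lemma 2.2.} (Smith inequality; cf. \cite{Sei}, \cite{SZ}, Section 2 of
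\cite{CGG}) {\it For any Liouville domain, with possibly degenerate boundary,
and any prime $p$,}
$$ \dim\SH^{pt}(W;\F_p)\ge\dim\SH^t(W;\F_p)\qquad\mbox{\it if } pt\notin\cS. $$

\st{Lemma 2.3.} (cf. \cite{GS}, Section 2 of \cite{CGG}) {\it If $\SH(W;\F)=0$,
there is $C>0$ such that $\SH^t\to\SH^{t+C}$ vanishes for all $t$.
Non-degeneracy is not needed. For a star-shaped domain the hypothesis holds, and
one constant $C$ serves for all fields.}

\medskip

Several orbits may have the same period, and we need a form of Lemma 2.2 which
distinguishes between them. For $x\in\cP$ and $t>0$ define
$$ b_x(t)=\begin{cases}
 b(t-)+2-2\,\rank\partial_{x^m},& \mbox{if } t=m\tau(x),\ m\in\N,\\
 b(t-),&\mbox{if } t\notin\tau(x)\N.\end{cases} $$
This is the dimension obtained when, among the orbits of period $t$, only the
iterate of $x$ is attached.

\st{Lemma 2.4.} {\it For all $x\in\cP$ and $t>0$ we have $b_x(2t)\ge b_x(t)$.}

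\st{Proof.} Take a smooth function $\chi:\Sigma\to[0,1]$ which is $1$ near $x$
and $0$ near the finitely many other prime orbits of period at most $3t$. The
form $\alpha_\epsilon=(1-\epsilon\chi)\alpha$ is the boundary form of a domain
$W_\epsilon$ with $(1-\epsilon)W\subset W_\epsilon\subset W$, where the factor
denotes scaling of the Liouville form.

By the Arzel\`a--Ascoli theorem, for small $\epsilon>0$ every orbit of
$\alpha_\epsilon$ of period at most $5t/2$ is close to an orbit of $\alpha$ of
period at most $5t/2$. It therefore lies in a region where $\chi$ is constant,
and is itself a reparametrized orbit of $\alpha$. So in this range the only
effect of the perturbation is to multiply the periods of the iterates of $x$ by
$1-\epsilon$.

Let $s\in\{t,2t\}$. Fix $\delta\in(0,t/4)$ with
$\cS\cap[s-\delta,s+\delta]\subset\{s\}$, and let $\epsilon$ be small in terms
of $\delta$. Because of the two inclusions above, the transfer maps identify the
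exact sequences of $W$ and $W_\epsilon$ for the action window
$(s-\delta,s+\delta)$. For both domains the homology of this window is
$\bigoplus_{\tau(y)=s}C(y)$, and the identification preserves the summands. This
is the usual stability of local Floer homology: the Floer and continuation
trajectories involved have energy tending to $0$ with $\epsilon$, so by
compactness they cannot join different orbits.

Put $\kappa=1-\epsilon/2$. The only possible orbit of $\alpha_\epsilon$ with
period in $(s-\delta,\kappa s)$ is the iterate $y$ of $x$ with $\tau(y)=s$. If
it exists, then by naturality the connecting map of this smaller window is
identified with $\partial_y$. In either case
$\dim\SH^{\kappa s}(W_\epsilon;\F_2)=b_x(s)$. Now apply Lemma 2.2 to
$W_\epsilon$ at $\kappa t$ and $2\kappa t$. \hb

\subsection{Index iteration and simultaneous recurrence}

By Long's iteration formula (cf. Theorem 8.3.1 of \cite{Lon}), for each
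$x\in\cP$ there are integers $r$ and $0\le e\le n-1$, and irrational numbers
$\theta_1,\ldots,\theta_e\in(0,1)$, such that
\begin{equation}
i(x^m)=mr+\sum_{j=1}^e\big(2[m\theta_j]+1\big),\qquad
\hat i(x)=r+2\sum_{j=1}^e\theta_j . \label{iter}
\end{equation}
We call $\rho(x)=\hat i(x)/\tau(x)$ the {\it ratio} of $x$. By (\ref{iter}),
\begin{equation}
|i(x^m)-\rho(x)\tau(x^m)|\le n-1. \label{mean}
\end{equation}
Since $\Sigma$ is compact, the linearized flow rotates at a bounded rate. Hence
there is $\rho_*$ with
\begin{equation}
|\rho(x)|\le\rho_*\qquad\mbox{for all }x\in\cP. \label{rho}
\end{equation}

For $d_1,\ldots,d_q>0$ and $\delta>0$ consider the Bohr set
$$ \cB(d_1,\ldots,d_q;\delta)
   =\{T\in\R\mid {\rm dist}(T,d_k\Z)<\delta,\ 1\le k\le q\}. $$

\st{Lemma 2.5.} {\it For every Bohr set there is $\ell>0$ such that each
interval of length $\ell$ contains a subinterval of length $\delta$ lying in the
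set.}

\st{Proof.} Let $g:\R\to\prod_k\R/d_k\Z$ be the diagonal homomorphism, and give
the torus the maximum metric. Finitely many balls of radius $\delta/2$, with
centres $g(T_1),\ldots,g(T_l)$, cover $g(\R)$. Thus for every $T$ some
$g(T-T_j)$ is within $\delta/2$ of $0$. The $\delta/2$-neighbourhood of $T-T_j$
then lies in the Bohr set. \hb

\medskip

Next we state the part of the enhanced common index jump theorem that we use
(cf. Theorem 3.5 of \cite{DLW}, and \cite{GG20}, \cite{CGG}). We need to control
the periods of the jumps and the gaps between them, so we include the short
proof.

\st{Lemma 2.6.} {\it Let $x_1,\ldots,x_q\in\cP$ have the same ratio $\rho$, and
let $\bar m\in\N$. There is $\ell>0$ such that every interval of length $\ell$
in $(0,\infty)$ contains a number $T$ for which there are $N\in\Z$ and
$m_1,\ldots,m_q\in\N_0$ with}
$$ |2m_k\tau(x_k)-T|<1,\qquad i(x_k^{2m_k+m})=2N+i(x_k^m),
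   \qquad 1\le k\le q,\ \ 1\le m\le\bar m. $$

\st{Proof.} Let $r_k,\theta_{k,j}$ be the data of $x_k$ in (\ref{iter}), and let
$\eta\in(0,1)$. Apply Lemma 2.5 to the numbers $2\tau(x_k)$ and
$\tau(x_k)/\theta_{k,j}$, with $\delta$ small. For positive $T$ in this Bohr set
there are integers $m_k\ge0$ and $n_{k,j}$ such that
$$ |2m_k\tau(x_k)-T|<\eta,\qquad |2m_k\theta_{k,j}-n_{k,j}|<\eta . $$
Choose $\eta$ smaller than all the distances from $m\theta_{k,j}$ to $\Z$ with
$1\le m\le\bar m$. Then $[(2m_k+m)\theta_{k,j}]=n_{k,j}+[m\theta_{k,j}]$, and
(\ref{iter}) gives $i(x_k^{2m_k+m})=2N_k+i(x_k^m)$ with
$N_k=m_kr_k+\sum_jn_{k,j}$. Moreover $|2N_k-\rho T|<(2n+|\rho|)\eta$. For small
$\eta$ the integers $N_k$ therefore coincide. \hb

\medskip

The last lemma of this section is related to Lawrence's theorem \cite{Law} on
closed subgroups of a torus which avoid an open set.

\st{Lemma 2.7.} {\it Let $A\subset(0,\infty)$ be the union of a family of
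progressions $c_\lambda+d_\lambda\N_0$ with $d_\lambda>0$. Suppose that the
number of points of $A$ in an open interval of length one is bounded. Then the
numbers $d_\lambda$ fall into finitely many commensurability classes.}

\st{Proof.} We may assume $A\ne\emptyset$. Take an open interval $U$ of length
one which contains the largest possible number of points of $A$, say
$t_1,\ldots,t_q$. Let $d_k$ be the step of a progression containing $t_k$.
Choose another point $t_0\in U$. Then choose $0<\delta<\min_kd_k$ so that the
$\delta$-neighbourhoods of $t_0,\ldots,t_q$ are disjoint and lie in $U$. Put
$\cB=\cB(d_1,\ldots,d_q;\delta)$.

If $T\in\cB$ is positive, then $A$ has a point within $\delta$ of $t_k+T$ for
each $k\ge1$. These are $q$ distinct points of $U+T$, all different from
$t_0+T$. By maximality,
\begin{equation}
t_0+T\notin A\qquad\mbox{for all positive }T\in\cB. \label{avoid}
\end{equation}

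Compose a smooth non-negative bump function at $0\in\prod_k\R/d_k\Z$ with the
diagonal map. This gives a function $\psi\ge0$ on $\R$ which vanishes outside
$\cB$, is at least $1$ on a smaller Bohr set, and has an expansion
$$ \psi(T)=\sum_\omega a_\omega e^{2\pi\sqrt{-1}\,\omega T},
   \qquad \sum_\omega|a_\omega|<\infty, $$
over countably many distinct real frequencies $\omega$. Its mean value $a_0$ is
positive by Lemma 2.5. Fix a finite set $\Omega\subset\R\setminus\{0\}$ with
$\sum_{\omega\notin\Omega\cup\{0\}}|a_\omega|<a_0$.

By (\ref{avoid}), $\psi(c_\lambda-t_0+ld_\lambda)=0$ for every $\lambda$ and all
large $l\in\N$. Averaging over $l$ gives
$$ 0=a_0+\sum_{\omega\ne0,\ \omega d_\lambda\in\Z}
     a_\omega e^{2\pi\sqrt{-1}\,\omega(c_\lambda-t_0)}. $$
So some $\omega\in\Omega$ occurs in this sum, and
$d_\lambda\in\omega^{-1}\Z$. \hb

\section{Some counting estimates and proofs of the main results}

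\subsection{Orbits in an interval of maximal dimension}

In this subsection we work under the following assumption.

\medskip

{\bf (BSH)} {\it The function $b(t)$ is bounded. Its maximum is denoted by $M$.}

\medskip

Choose $0<s_1<s_2$ such that $[s_1,s_2]$ misses $\cS$ and $b=M$ on it. Put
$J_k=(2^ks_1,2^ks_2)$ for $k\in\N_0$. If $t\notin\cS$, then $t/2\notin\cS$. So
Lemma 2.2 gives
\begin{equation}
b(t)=M\qquad\mbox{for all }t\in J_k\setminus\cS,\ k\in\N_0. \label{max}
\end{equation}

\st{Lemma 3.1.} {\it Assume (BSH), and let $y_1,\ldots,y_q$ be all the orbits of
period $t\in J_k$. Then each $\partial_{y_a}$ has rank one, and in (\ref{les})}
$$ \ker\partial=\bigoplus_a\ker\partial_{y_a},\qquad
   {\rm im}\,\partial=\bigoplus_a{\rm im}\,\partial_{y_a}. $$

\st{Proof.} Let $y_a$ be an iterate of $x\in\cP$. By (\ref{max}) and $k$
applications of Lemma 2.4,
$$ M+2-2\,\rank\partial_{y_a}=b_x(t)\ge b_x(2^{-k}t)=M. $$
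Hence $\rank\partial_{y_a}\le1$. On the other hand, (\ref{les}) gives
$b(t+)=b(t-)+2q-2\,\rank\partial$, and so $\rank\partial=q$ by (\ref{max}). Thus
the $q$ images are linearly independent lines, which proves all the
assertions. \hb

\medskip

The map $\partial_y$ is homogeneous. So if it has rank one, its kernel is
spanned by $\hat y$ or by $\check y$. We call $y$ {\it rising} in the first case
and {\it neutral} in the second. For $j\in\Z$ put
$$ D_j(t)=\sum_{l>j}\dim\SH^t_l(W;\F_2). $$

\st{Lemma 3.2.} {\it Under (BSH) the following hold for every $k$.

(i) Every odd iterate with period in $J_k$ is rising.

(ii) For $t\in J_k$, the difference $D_j(t+)-D_j(t-)$ is the number of rising
orbits of period $t$ whose index is $j$ or $j+1$. In particular $D_j$ is
non-decreasing on $J_k$.

(iii) For every $j\in\Z$, at most $M$ odd iterates with period in $J_k$ have
index $j$.}

\st{Proof.} Suppose that an odd iterate $y$ is neutral. Then Lemma 2.1(ii) gives
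$\partial\hat y=\partial\Delta\check y=\Delta\partial\check y=0$. Thus
$\partial_y=0$, which contradicts Lemma 3.1. This proves (i).

By (\ref{les}), the graded space $\SH^{t+}$ is isomorphic to
$(\SH^{t-}/{\rm im}\,\partial)\oplus\ker\partial$. By Lemma 3.1 the orbits of
period $t$ contribute to it independently. A rising orbit $y$ removes one
dimension in degree $i(y)-1$ and adds one in degree $i(y)+1$. A neutral orbit
removes one dimension in degree $i(y)$ and adds one in the same degree. This
proves (ii). Since $0\le D_j\le M$, (iii) follows from (i) and (ii). \hb

\subsection{Proofs of Theorems 1.1 and 1.2 and Corollary 1.3}

Let $\cP'\subset\cP$ satisfy
$\sigma(\cP')\equiv\sum_{x\in\cP'}1/\tau(x)<\infty$. By dominated convergence,
the number of iterates of members of $\cP'$ with period at most $T$ is
\begin{equation}
\sum_{x\in\cP'}\Big[\frac T{\tau(x)}\Big]=\sigma(\cP')\,T+o(T)
\qquad\mbox{as }T\to\infty. \label{count}
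\end{equation}

\st{Proof of Theorem 1.2.} Clearly (i) implies (ii).

Assume (ii). Let $(s_1,s_2)$ be any bounded interval in $(0,\infty)$ which
misses $\cS$, and let $b_0$ be the value of $b$ on it. By Lemma 2.2, $b\ge b_0$
on $(2^ks_1,2^ks_2)\setminus\cS$. By Lemmas 2.1 and 2.3, for almost every $t$
the number $b(t)$ is at most twice the number of orbits with period in
$(t,t+C)$. Integrate this inequality over $(2^ks_1,2^ks_2)$. Each orbit is
counted on a set of measure at most $C$, so (\ref{count}) gives
$$ b_0\,2^k(s_2-s_1)\le 2C\sigma\,2^k(s_2-s_1)+o(2^k). $$
Hence $b_0\le2C\sigma$, and (iii) holds.

Now assume (iii), which is (BSH). Claims 1--4 below prove (i), and Claim 5 is
the last assertion of the theorem. Put $\cP_\rho=\{x\in\cP\mid\rho(x)=\rho\}$.

\st{Claim 1:} {\it For all $\rho\in\R$ and $j\in\Z$, at most $M$ odd iterates of
members of $\cP_\rho$ have index $j$.}

\st{Proof.} Suppose that there are $M+1$ of them. Let $x_1,\ldots,x_q$ be the
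underlying prime orbits, and let $\bar m$ be the largest multiplicity. Since
$|J_k|\to\infty$, for large $k$ we can choose $T$ in Lemma 2.6 with
$$ [\,T-1,\ T+1+\bar m\max_a\tau(x_a)\,]\subset J_k. $$
Replace each given iterate $x_a^m$ by $x_a^{2m_a+m}$. We obtain $M+1$ distinct
odd iterates with periods in $J_k$, all of index $2N+j$. This contradicts Lemma
3.2(iii).

\st{Claim 2:} {\it At most $M$ of the sets $\cP_\rho$ are non-empty.}

\st{Proof.} Suppose that $x_0,\ldots,x_M\in\cP$ have distinct ratios
$\rho_0,\ldots,\rho_M$. Put $R=1+\max_a|\rho_a|$ and
$\ell=1+2\max_a\tau(x_a)$. By Lemma 3.2(ii), the function
$$ \Phi_k(t)=\sum_{|j|\le2^kRs_2}D_j(t) $$
is non-decreasing on $J_k$, with values in $[0,M(2^{k+1}Rs_2+1)]$. For large
$k$, the interval $J_k$ contains at least $2^k(s_2-s_1)/(2\ell)$ disjoint closed
intervals of length $\ell$ with endpoints outside $\cS$. On one of them, say
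$[v,v+\ell]$, the function $\Phi_k$ increases by at most $B$, where $B\in\N$
does not depend on $k$. So at most $B$ of the functions $D_j$ with
$|j|\le2^kRs_2$ are non-constant on $[v,v+\ell]$.

Each $x_a$ has an odd iterate $y_a$ with period $t_a\in(v,v+\ell)$. Put
$j_a=i(y_a)-1$. By (\ref{mean}), $|j_a-\rho_av|\le R\ell+n$. Since
$2^ks_1<v<2^ks_2$, for large $k$ the intervals
$$ I_a=[\,j_a-B-1,\ j_a+B\,],\qquad 0\le a\le M, $$
are pairwise disjoint and lie in $[-2^kRs_2,2^kRs_2]$.

As $y_a$ is rising, $\partial\check y_a$ is a non-zero class of degree $j_a$ in
$\SH^{t_a-}$. Choose integers $j'<j_a\le j''$ in $I_a$ for which $D_{j'}$ and
$D_{j''}$ are constant on $[v,v+\ell]$. This is possible because there are $B+1$
candidates for each. Then
$$ D_{j'}(v)-D_{j''}(v)=D_{j'}(t_a-)-D_{j''}(t_a-)\ge1. $$
Thus $\SH^v$ is non-zero in some degree in each $I_a$. This gives $b(v)\ge M+1$,
a contradiction.

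\st{Claim 3:} {\it At most $M$ prime orbits have periods in a given
commensurability class.}

\st{Proof.} If $q$ prime orbits have commensurable periods, they have iterates
with a common period $t$. Over $\F_2$ each of these iterates, good or not, has
two-dimensional local homology. So (\ref{les}) gives $2q\le b(t-)+b(t+)\le2M$.

\st{Claim 4:} {\it Each $\cP_\rho$ is finite.}

\st{Proof.} The periods of the odd iterates of $x\in\cP_\rho$ form the
progression $\tau(x)+2\tau(x)\N_0$. By (\ref{mean}), the iterates of members of
$\cP_\rho$ with periods in a given unit interval have at most $|\rho|+2n$
different indices. By Claim 1, the union of the progressions therefore has at
most $M(|\rho|+2n)$ points in that interval. Lemma 2.7 shows that the periods
$\tau(x)$, $x\in\cP_\rho$, lie in finitely many commensurability classes. Now
use Claim 3.

\st{Claim 5:} {\it $\hat i(x)>0$ for every $x\in\cP$.}

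\st{Proof.} If $\hat i(x)=0$, then infinitely many odd iterates of $x$ have the
same index by (\ref{mean}). This contradicts Claim 1.

If $\hat i(x)<0$, choose an even $d\in\N$ with $d\,\hat i(x)<-2n$. For large $k$
there is an odd $m$ such that the periods $t_0<\cdots<t_M$ of
$x^m,x^{m+d},\ldots,x^{m+Md}$ lie in $J_k$. By (\ref{mean}) their indices
satisfy $j_0>\cdots>j_M$. Lemma 3.2 gives $D_{j_0}(t_0+)\ge1$ and
$$ D_{j_a}(t_a+)\ge D_{j_a}(t_{a-1}+)+1\ge D_{j_{a-1}}(t_{a-1}+)+1,
   \qquad 1\le a\le M. $$
So $D_{j_M}(t_M+)\ge M+1$, which is impossible.

\medskip

By Claims 2 and 4, $\cP$ is finite. Theorem 1.2 is proved. \hb

\st{Proof of Theorem 1.1.} A star-shaped domain has $c_1=0$ and vanishing
symplectic homology. So the dichotomy is the implication
(ii)$\Rightarrow$(i) of Theorem 1.2. If the upper limit in the statement were
finite, then $\sigma=\int_0^\infty\cN(T)T^{-2}dT$ would converge. \hb

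\st{Proof of Corollary 1.3.} We begin with an observation. Suppose that for some
$d,B\in\N$, no integer is the index of more than $B$ orbits $x^m$ with $x\in\cP$
and $m\equiv1\pmod d$. By (\ref{mean}) and (\ref{rho}), every finite set
$\cP'\subset\cP$ satisfies
$$ \sum_{x\in\cP'}\Big(\frac T{d\,\tau(x)}-1\Big)\le B\,(2\rho_*T+2n)
   \qquad\mbox{for all }T>0. $$
Letting $T\to\infty$, we get $\sigma\le2dB\rho_*$. So $\cP$ is finite by Theorem
1.1. Since odd iterates are good, the case $d=2$ proves (ii).

In (i), the ``if'' part is Theorem C of \cite{CGG}. Conversely, assume
(\ref{one}) for a field $\F$, and use (\ref{les}) over $\F$. At each period at
most one orbit $y$ has $C(y)\ne0$, and then $\partial_y$ has rank one. The
generator of $\SH^t$ has degree $n$ for small $t$. As in Lemma 3.2, its degree
passes from $i(y)-1$ to $i(y)+1$ at a rising orbit $y$, and does not change at a
neutral one. Therefore the rising orbits have distinct indices, all at least
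$n+1$.

Let $d=2$ if $\F$ has characteristic $0$, and $d=2p$ if it has characteristic
$p>0$. If $m\equiv1\pmod d$, then $x^m$ is good and $m$ is invertible in $\F$.
So $x^m$ is rising by Lemma 2.1(ii). The observation, with $B=1$, shows that
$\cP$ is finite. Taking $m=1$ we also get $i(x)\ge n+1$ for all $x\in\cP$. Then
$r\ge2$ in (\ref{iter}), so $i(x^m)\ge i(x)$ for all $m$, and $\Sigma$ is
dynamically convex. \hb

\section{Some further information about degenerate hypersurfaces}

In this section $\Sigma\subset\R^{2n}$ is any compact star-shaped hypersurface
with $\sigma<\infty$. Again there are finitely many orbits below any given
period. So all orbits are isolated, and (\ref{les}), (\ref{rho}) and
(\ref{count}) remain valid. The local homology $C(y;\F)$ lies in the degrees
$[\hat i(y)-n+1,\hat i(y)+n]$. For $x\in\cP$ we have
\begin{equation}
\dim C(x^m;\F)\le h(x) \label{loc}
\end{equation}
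with $h(x)$ independent of $m$ and $\F$. Indeed, the left side is at most twice
the dimension of the local Floer homology of the $m$-th power of the return map.
Up to a shift, this homology is that of one of finitely many fixed powers (cf.
\cite{GG10}, \cite{McL}, Section 2 of \cite{CGG}).

Call $x\in\cP$ {\it essential} if $C(x^m;\Q)\ne0$ for all $m$ in some
progression $m_x+d_x\N_0$, where $m_x,d_x\in\N$. For example, $x$ is essential
if all its iterates are non-degenerate.

Lemma 3.2 is no longer available. We replace it by the $\Z/p$-equivariant Floer
theory of Shelukhin and Zhao, applied to the Hamiltonians which define
$\SH$ and written with homological grading. Let $\SH^{(a,b)}$ be the homology of
the action window $(a,b)$ over $\F_p$, with the convention $\SH^{(0,b)}=\SH^b$.

\st{Proposition 4.1.} (cf. \cite{SZ}) {\it Let $p$ be an odd prime. For
$0\le a<b$ outside $\cS$ there are finitely generated graded $\F_p[u]$-modules
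$E^{(a,b)}$, with $\deg u=-2$, which have the following properties.

(i) For $a<b<c$ there is an exact triangle
$E^{(a,b)}\to E^{(a,c)}\to E^{(b,c)}\to$.

(ii) If $a>0$ and $(a,b)\cap\cS\subset\{t\}$, then $E^{(a,b)}$ is the direct sum
of local modules $E(y)$ over the orbits $y$ of period $t$.

(iii) For $E=E^{(a,b)}$ there is an exact sequence
$\cdots\to E_{j+2}\stackrel{u}{\to}E_j\to K_j\to E_{j+1}\stackrel{u}{\to}\cdots$.
Here $K$ is the homology of the cone of $1-g$ on the Floer complex, where $g$
generates $\Z/p$. Thus $\dim K_j\le\dim\SH^{(a,b)}_j+\dim\SH^{(a,b)}_{j+1}$, and
$K\ne0$ if $\SH^{(a,b)}\ne0$. The same holds for $E(y)$ and $C(y;\F_p)$.

(iv) The rank of $E^{(a,b)}$ over $\F_p[u]$ is $2\dim\SH^{(a/p,b/p)}$.}

\st{Lemma 4.2.} {\it There is $M_*$ such that $\dim\SH^t(W;\F_p)\le M_*$ for all
$t$ and all primes $p$. Moreover, let $\ell>0$ and let $\cB'$ be a translate of
a Bohr set. Then there are an odd prime $p$, a finite set $\cP_1\subset\cP$ and
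arbitrarily large $a\in\cB'$ with the following properties.

(i) Every orbit $y$ with period in $(a,a+\ell)$ is an iterate of a member of
$\cP_1$, and $E(y)$ lies in the degrees $[\hat i(y)-n,\hat i(y)+n]$.

(ii) $E=E^{(a,a+\ell)}$ is a torsion module with at most $2M_*$ generators, and
$\dim E_j=\sum_y\dim E_j(y)$, the sum being over the orbits in (i).}

\st{Proof.} For a prime $p$ and a bounded interval $J\subset(0,\infty)$ which
misses $\cS$, put $J_k=p^kJ$. By (\ref{count}), those $a\in J_k$ for which
$(a,a+\ell)$ contains the period of an iterate of a member of $\cP'$ form a set
of measure at most $(\ell\,\sigma(\cP')+o(1))|J_k|$.

Choose a finite set $\cP_0$ with $C\sigma(\cP\setminus\cP_0)<1$, where $C$ is
given by Lemma 2.3. For large $k$ there is $a\in J_k$, with $a,a+C\notin\cS$,
such that only iterates of members of $\cP_0$ have periods in $(a,a+C)$. Lemmas
2.2 and 2.3 and (\ref{loc}) give, for $t\in J$,
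$$ \dim\SH^t(W;\F_p)\le\dim\SH^a(W;\F_p)
   \le\sum_{x\in\cP_0}h(x)\Big(1+\frac C{\tau(x)}\Big)\equiv M_*. $$

By Lemma 2.5, $\cB'$ fills at least a fixed proportion $\gamma>0$ of every long
interval. Choose a finite set $\cP_1$ and an odd prime $p$ with
$\ell\,(\sigma(\cP\setminus\cP_1)+\sigma/p)<\gamma$. Choose $J$ so that
$\dim\SH^t(W;\F_p)$ takes its maximum $M_p\le M_*$ on $J$. By Lemma 2.2 the
dimension is then $M_p$ on every $J_k\setminus\cS$. The number of orbits of
period at most $T$ with multiplicity divisible by $p$ is $\sigma T/p+o(T)$.
Hence for all large $k$ there is $a\in\cB'$, with $[a,a+\ell]\subset J_k$ and
$a,a+\ell\notin\cS$, such that each orbit with period in $(a,a+\ell)$ has the
form $x^m$ with $x\in\cP_1$ and $p\nmid m$.

In particular $(a/p,(a+\ell)/p)$ misses $\cS$. By Proposition 4.1(iv), the
modules of all subwindows of $(a,a+\ell)$ are torsion, and so are the modules
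$E(y)$. A non-zero element of top degree in $E(y)$ is not divisible by $u$, and
one of bottom degree is killed by $u$. The degree bound in (i) now follows from
Proposition 4.1(iii).

Let $t\in J_k\setminus\cS$. The module $E^{(0,t)}$ has rank $2M_p$, and the
corresponding space $K$ has dimension at most $2M_p$. But $\dim K$ is the rank
plus twice the number of cyclic torsion summands. Thus $E^{(0,t)}$ is free. A
map from a torsion module to a free module vanishes, so
$$ 0\to E^{(0,t)}\to E^{(0,t')}\to E^{(t,t')}\to0 $$
is exact for all $t<t'$ in $[a,a+\ell]\setminus\cS$. Applying this to the whole
window, and to each period in it, proves (ii). \hb

\st{Theorem 4.3.} {\it Let $\Sigma\subset\R^{2n}$ be any compact star-shaped
hypersurface. Then either $\sum_{x\in\cP}1/\tau(x)=\infty$, or all of the
following hold:

(i) the periods of the essential prime orbits fall into finitely many
commensurability classes;

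(ii) only finitely many prime orbits have all their iterates non-degenerate;

(iii) no essential prime orbit has mean index zero.}

\st{Proof.} Assume $\sigma<\infty$. Call the iterates $x^m$ with $x$ essential
and $m\in m_x+d_x\N_0$ {\it marked}. By the universal coefficient theorem and
Proposition 4.1(iii), $E(y)\ne0$ for every marked $y$ and every odd prime $p$.

Suppose that an open interval $(c,c+1)$ contains $q$ distinct periods of marked
orbits. As in the proof of Lemma 2.7, there is a Bohr set $\cB$ such that
$(a,a+1)$ contains at least $q$ such periods for all large $a\in c+\cB$. Apply
Lemma 4.2 with $\ell=1$ and $\cB'=c+\cB$. The resulting module $E$ has
$\dim E\ge q$.

By Lemma 4.2 and (\ref{rho}), each degree occurring in $E$ is within $\rho_*+n$
of one of the numbers $\rho(x)a$, $x\in\cP_1$. Since $\cP_1$ is finite, for
large $a$ the ranges belonging to different ratios are more than $2$ apart. The
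degrees of a graded cyclic $\F_p[u]$-module form a progression of step $2$. So
each of the at most $2M_*$ cyclic summands of $E$ lies in one range, and
$$ q\le\dim E\le2M_*(\rho_*+n+1). $$
This bound does not depend on $c$. Lemma 2.7, applied to the progressions of
marked periods, gives (i).

The orbits in (ii) are essential. The proof of Claim 3 shows that at most $M_*$
of them have periods in one commensurability class. So (ii) follows from (i).

Finally, suppose that $x$ is essential and $\hat i(x)=0$. Apply Lemma 4.2 with
any Bohr set, and with $\ell$ so large that every interval $(a,a+\ell)$ with
large $a$ contains the periods of more than $2M_*(2n+1)$ marked iterates of $x$.
Each of them contributes to $E$ in the degrees $[-n,n]$. But $\dim E_j\le2M_*$
for all $j$, because $E$ has at most $2M_*$ generators. This contradiction
proves (iii). \hb

\begin{thebibliography}{CFHW96}
\addtolength{\itemsep}{-0.5ex}

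\bibitem[BO17]{BO} F. Bourgeois and A. Oancea, $S^1$-equivariant symplectic
homology and linearized contact homology. {\it Int. Math. Res. Not.} (2017),
3849--3937.
\bibitem[CFHW96]{CFHW} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki,
Applications of symplectic homology II: Stability of the action spectrum.
{\it Math. Z.} 223 (1996), 27--45.
\bibitem[CGG24]{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Closed
orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity
conjectures. arXiv:2410.13093.
\bibitem[CGG26a]{CGG26a} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel,
Filtered symplectic homology and closed Reeb orbits. arXiv:2606.13372.
\bibitem[CGG26b]{CGG26b} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, On the
Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.
\bibitem[CHHL23]{CHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and
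H. Liu, Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture.
arXiv:2310.07636.
\bibitem[DLW16]{DLW} H. Duan, Y. Long and W. Wang, The enhanced common index
jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler
manifolds. {\it Calc. Var. PDE} 55 (2016), Art. 145.
\bibitem[DX22]{DX} H. Duan and D. Xie, Multiplicity and stability of closed
geodesics on positively curved Finsler $4$-spheres. arXiv preprint (2022).
\bibitem[FZ26]{FZ} Z. Fan and Z. Zhao, Multiple closed characteristics on
compact star-shaped hypersurfaces under mean index conditions. arXiv:2611.30783.
\bibitem[FP26]{FP} R. Fernandes and J. Pering, On the growth rate of Reeb orbit
on star-shaped hypersurfaces. arXiv:2605.12463.
\bibitem[FH03]{FH} J. Franks and M. Handel, Periodic points of Hamiltonian
surface diffeomorphisms. {\it Geom. Topol.} 7 (2003), 713--756.
\bibitem[GG10]{GG10} V. L. Ginzburg and B. Z. G\"urel, Local Floer homology and
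the action gap. {\it J. Symplectic Geom.} 8 (2010), 323--357.
\bibitem[GG20]{GG20} V. L. Ginzburg and B. Z. G\"urel, Lusternik--Schnirelmann
theory and closed Reeb orbits. {\it Math. Z.} 295 (2020), 515--582.
\bibitem[GS18]{GS} V. L. Ginzburg and J. Shon, On the filtered symplectic
homology of prequantization bundles. {\it Internat. J. Math.} 29 (2018),
1850071.
\bibitem[G\"ur15]{Gur} B. Z. G\"urel, Perfect Reeb flows and action-index
relations. {\it Geom. Dedicata} 174 (2015), 105--120.
\bibitem[Hin93]{Hin} N. Hingston, On the growth of the number of closed
geodesics on the two-sphere. {\it Int. Math. Res. Not.} (1993), 253--262.
\bibitem[HWZ98]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on
three-dimensional strictly convex energy surfaces. {\it Ann. of Math.} 148
(1998), 197--289.
\bibitem[Law91]{Law} J. Lawrence, Finite unions of closed subgroups of the
$n$-dimensional torus. {\it DIMACS Ser. Discrete Math. Theoret. Comput. Sci.} 4
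(1991), 433--441.
\bibitem[LLX26]{LLX} Z. Li, H. Liu and Z. Xu, Nonvanishing of mean indices and
stability of symmetric closed characteristics on symmetric star-shaped
hypersurfaces in $\R^4$. arXiv:2611.29530.
\bibitem[Lon02]{Lon} Y. Long, Index Theory for Symplectic Paths with
Applications. Progress in Math. 207, Birkh\"auser, 2002.
\bibitem[LZ02]{LZ} Y. Long and C. Zhu, Closed characteristics on compact convex
hypersurfaces in $\R^{2n}$. {\it Ann. of Math.} 155 (2002), 317--368.
\bibitem[McL12]{McL} M. McLean, Local Floer homology and infinitely many simple
Reeb orbits. {\it Algebr. Geom. Topol.} 12 (2012), 1901--1923.
\bibitem[Rab78]{Rab} P. H. Rabinowitz, Periodic solutions of Hamiltonian
systems. {\it Comm. Pure Appl. Math.} 31 (1978), 157--184.
\bibitem[Sei15]{Sei} P. Seidel, The equivariant pair-of-pants product in fixed
point Floer cohomology. {\it Geom. Funct. Anal.} 25 (2015), 942--1007.
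\bibitem[She22]{She} E. Shelukhin, On the Hofer--Zehnder conjecture.
{\it Ann. of Math.} 195 (2022), 775--839.
\bibitem[SZ21]{SZ} E. Shelukhin and J. Zhao, The $\Z/(p)$-equivariant
product-isomorphism in fixed point Floer cohomology. {\it J. Symplectic Geom.}
19 (2021), 1101--1188.
\bibitem[Vit99]{Vit} C. Viterbo, Functors and computations in Floer homology
with applications, I. {\it Geom. Funct. Anal.} 9 (1999), 985--1033.
\bibitem[Zha19]{Zha} J. Zhao, Periodic symplectic cohomologies.
{\it J. Symplectic Geom.} 17 (2019), 1513--1578.

\end{thebibliography}
\end{document}
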